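\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\enc}{\mathsf{Enc}}
\newcommand{\dec}{\mathsf{Dec}}
\newcommand{\hash}{\mathsf{hash}}
\newcommand{\DE}{\mathsf{DE}}
\newcommand{\sg}{\operatorname{sg}}

\title{Efficient Codes at the Gilbert--Varshamov Redundancy\\ for a Growing Number of Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study binary codes for $k$ worst-case deletions, where $k$ may grow with the message length $n$. A greedy argument shows that about $2k\log n$ redundant bits suffice. Recent explicit codes reach this bound for fixed $k$, but the exponents of their running times grow with $k$. For growing $k$, efficient codes were known to match it only up to a constant factor, at best.

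For every $\eps>0$ and every $k\le n/\log n$, we construct a code with redundancy at most $(2k-1+\eps k)\log n$. Encoding and decoding are deterministic and take polynomial time, with an exponent that does not depend on $k$. This matches the Gilbert--Varshamov bound, up to a factor $1+\eps$, for all $k=n^{o(1)}$.
\end{abstract}

\section{Introduction}

A set of binary strings of length $N$ is a $k$-deletion code if no two of its members share a subsequence of length $N-k$. If it encodes $n$ message bits, its redundancy is $N-n$. The counting arguments of Levenshtein~\cite{Lev66} show that for $k=n^{o(1)}$ the least possible redundancy $r(n,k)$ satisfies
\begin{equation}\label{eq:bounds}
(1-o(1))\,k\log n\le r(n,k)\le (2+o(1))\,k\log n .
\end{equation}
The upper bound is the Gilbert--Varshamov (GV) bound for deletions, and its proof is an exponential-time greedy search. For $k=1$ the Varshamov--Tenengolts code attains the lower bound.

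For fixed $k\ge2$, Brakensiek, Guruswami and Zbarsky~\cite{BGZ} gave the first efficient codes of logarithmic redundancy. Their codes use $O(k^2\log k\log n)$ redundant bits and run in time $O_k(n\log^4n)$. The coefficient of $\log n$ was later lowered to $8k$~\cite{SB}, to $4k$~\cite{SGB}, and to $4$ for $k=2$~\cite{GH}. Three recent papers reach $2k$ for every fixed $k$~\cite{BWHV,GSY,XC}. En Gad showed that $2k-1$ is achievable~\cite{EGa} and then made this explicit~\cite{EGb}.

The four recent explicit constructions enumerate error patterns, so they are polynomial only when $k$ is constant. For example, encoding takes time $O_k(n^{2k+2}\log^2n)$ in~\cite{BWHV}. A linear-time code with coefficient $4$ is known for two edits~\cite{LSYG}.

When $k$ grows, Cheng, Jin, Li and Wu~\cite{CJLW} achieve redundancy $O(k\log n)$ in polynomial time, with an unspecified constant. To our knowledge, no published polynomial-time construction reaches the upper bound in \eqref{eq:bounds} for any unbounded $k$.

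\subsection{Our result}

We reach that bound, up to a factor $1+\eps$, throughout the range $k=n^{o(1)}$.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1)$. For all sufficiently large $n$ and every $1\le k\le n/\log n$, there are a length
\[ N\le n+(2k-1+\eps k)\log n \]
and maps $\enc:\{0,1\}^n\to\{0,1\}^N$ and $\dec:\{0,1\}^{N-k}\to\{0,1\}^n$ such that $\dec(s')=s$ whenever $s'$ is obtained from $\enc(s)$ by $k$ deletions. Both maps are computable deterministically in time $n^{O(1/\eps)}$.
\end{theorem}

The only slow step is a preliminary map of the message into a set of typical strings. Randomness speeds it up without introducing any decoding error.

\begin{theorem}\label{thm:fast}
With $O_\eps(\log^2n)$ more redundant bits, the code can be given a deterministic decoder running in time $n(k\log n)^{O(1)}$ and a randomized encoder with the same expected time. Every possible output of the encoder is decoded correctly under every pattern of $k$ deletions.
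\end{theorem}

For polylogarithmic $k=\omega(\log n)$, this gives redundancy $(2+\eps+o(1))k\log n$ in near-linear time. For fixed $k$, Theorem~\ref{thm:main} does not improve the redundancy of~\cite{EGb}; the gain there is a running-time exponent independent of $k$. We do not close the factor of two in \eqref{eq:bounds}.

\subsection{Our approach}

As in~\cite{BGZ}, we cut the string at patterns that already occur in it. Suppose the receiver could find the resulting cells and knew the parity of each cell's length. A cell with an odd number of deletions would then be an erasure, and any other damaged cell would account for at least two deletions. So $k$ Reed--Solomon checks, about $k\log n$ bits, would protect a short hash of every cell. This leaves $k\log n$ bits for \emph{both} the cuts and the parities.

We therefore define an integer vector $\Phi(x)$, with about $n^{1+\eps/4}$ coordinates, such that each deletion changes exactly one coordinate by one. Such a vector can be recovered from about $k\log n$ bits. Its coordinates are indexed by labels of robust patterns, which we call sites.

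The labels are too short to be distinct, so cells that share a label must be treated as one symbol. The two parties then have to agree on which sites exist, although any definition has borderline cases. We give each site an integer strength and let $\Phi$ record which strength thresholds are unsafe to use. When a deletion changes this record, it does so \emph{instead of} changing a parity, so the record is essentially free.

These steps repair all cells except those near large clusters of deletions. There are few such cells, and a cheaper final stage repairs them.

\subsection{Deletion codes and synchronization protocols}

Like that of~\cite{BGZ}, our construction is a one-way synchronization protocol for typical strings, preceded by an encoding into such strings. For arbitrary strings, deterministic protocols with $O(k\log^2(n/k))$ bits are due to Cheng et al.~\cite{CJLW} and Haeupler~\cite{Hae}. We use them only on short strings. We also use the reconciliation method of Minsky, Trachtenberg and Zippel~\cite{MTZ}. Our final stage is in the spirit of the multilevel protocol of Irmak, Mihaylov and Suel~\cite{IMS}. The encoding into typical strings is the signed counting method of Gabrys, Singhvi and Yaakobi~\cite{GSY}.

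\subsection{Organization}

Section~\ref{sec:prelim} collects known tools. Section~\ref{sec:hash} defines regular strings and gives a hash that protects them. Section~\ref{sec:enc} encodes messages as regular strings. Section~\ref{sec:proof} proves the two theorems, and Section~\ref{sec:end} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. The \emph{positions} $0,\dots,|y|$ of a string $y$ lie between its symbols, and $y(i,j]=y_{i+1}\cdots y_j$. The \emph{height} at position $i$ is $h(i)=\sum_{j\le i}(2y_j-1)$. An \emph{edit} is an insertion or a deletion.

\begin{lemma}[\cite{CJLW,Hae}]\label{lem:de}
Let $s/d$ exceed an absolute constant. There is a hash $\DE_d$ on $\{0,1\}^s$, of length $O(d\log^2(s/d))$, that determines $y$ given any string within $d$ edits of $y$. There is also a binary code for $s$-bit messages that corrects $d$ edits with redundancy $O(d\log^2(s/d))$. All algorithms are deterministic and take time $s^{O(1)}$.
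\end{lemma}

We apply $\DE_d$ to a shorter string of known length by padding it with zeros.

\begin{lemma}[\cite{MTZ}]\label{lem:mtz}
Multisets over a universe of size $U$ have a hash of length $d\lceil\log(U+d)\rceil+\lceil\log(2d+1)\rceil$ that determines a multiset given any other within $\ell_1$ distance $d$. For multisets of size $s$, the algorithms are deterministic and take time $s(d\log U)^{O(1)}$.
\end{lemma}
\begin{proof}
Embed the universe in a field of characteristic two with $d$ spare elements. Record the size of the multiset modulo $2d+1$, and the values of its characteristic polynomial at the spare elements. The ratio of the two characteristic polynomials is $A/B$, with $A,B$ monic, $\deg A+\deg B\le d$, and $\deg A-\deg B$ known. Solve a linear system for a pair $A',B'$ with these properties and the right $d$ ratios. Then $A'B-AB'$ has degree below $d$ and $d$ roots, so $A'/B'=A/B$. Factor using Berlekamp's algorithm.
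\end{proof}

\begin{lemma}[Reed--Solomon decoding]\label{lem:rs}
Let $\alpha_1,\dots,\alpha_s\in\F_{2^r}$ be distinct and nonzero. The $d$ checks $\sum_iv_i\alpha_i^j$, $0\le j<d$, determine $v\in\F_{2^r}^s$ from a copy with $a$ erasures and $b$ errors whenever $a+2b\le d$, in time $s(dr)^{O(1)}$. In particular, $b$ wrong entries in a list of at most $n$ strings of $P$ bits can be corrected using $O(b(P+\log n))$ bits.
\end{lemma}

\section{Deletion-correcting hash for regular strings}\label{sec:hash}

Fix $\eps$. Let $A$ be a large absolute constant, and let $C$ be an absolute constant that is large in terms of $A$; both are integers. Put $\eta=\eps/4$, $M=\lceil2/\eta\rceil$, $m=\lceil A/\eps\rceil$, and
\begin{gather*}
\ell=\lceil(1+\eta)\log n\rceil,\qquad t=\lceil\log n\rceil^C,\qquad K=t^2,\qquad J=t^3,\qquad T=4K(2J+1),\\
W=T^2,\qquad H=AT\lceil\sqrt{\log\log n}\,\rceil,\qquad e=\lceil\sqrt{\log n}\,\rceil,\qquad f=3\lceil\log n\rceil .
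\end{gather*}
Let $Q$ be the least odd integer $\ge\ell^3H^2$, and $\Lambda$ the least odd integer $\ge\ell Q+2W$. Put $L=2t(\Lambda+W)$, and let $D$ be the least number $\ge(2M+2)L$ of the form $4f\cdot2^i$. All of these are at most polylogarithmic in $n$ and independent of $k$. We take $n$ large in terms of $\eps$. Terms $o(\cdot)$ are uniform in $k$.

\subsection{Sites}

For a position $p$ and $1\le i\le \ell$, let $S_i(p)=h(p+iQ)-h(p+(i-1)Q)$. Let $\sg(p)\in\{\pm\}^\ell$ be the vector of signs of these odd numbers.

\begin{df}
A \emph{frame} is a quadruple of positions $a\le p\le q\le b$ with $q-p\ge\ell Q$. Its \emph{core} is $[p,q]$, its \emph{span} is $(a,b]$, and its \emph{label} is $\sg(p)$. Its \emph{score} is the minimum of
\begin{gather*}
h(a)-h(p)-H,\qquad h(b)-h(q)-H,\qquad H/4-\omega,\qquad \min_i|S_i(p)|-H,\\
W-(p-a),\qquad W-(b-q),\qquad W-|q-p-\Lambda|,
\end{gather*}
where $\omega=\max\{|h(i)-h(j)|:i,j\in[p,q],\ |i-j|\le2W\}$. A frame is \emph{valid} if its score is nonnegative.
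\end{df}

Thus a valid frame is a steep descent, a long calm core, and a steep ascent.

\begin{lemma}\label{lem:overlap}
If the cores $[p,q]$ and $[p',q']$ of two valid frames intersect, then $|p-p'|<W$, $|q-q'|<3W$, and the labels agree.
\end{lemma}
\begin{proof}
Say $p\le p'\le q$. If $a'\ge p$, the descent $[a',p']$ lies in the first core, contradicting $\omega\le H/4$. So $p'-p<p'-a'\le W$, and the bound on $|q-q'|$ follows. The positions defining $\sg(p)$ and $\sg(p')$ all lie in the first core. Hence $|S_i(p)-S_i(p')|\le H/2$, and the signs agree.
\end{proof}

Since cores are much longer than $W$, intersection of cores is an equivalence relation on valid frames. The \emph{strength} $s(u)$ of a class $u$ is half its largest score, rounded down. A \emph{site} is a class of positive strength. Sites are ordered from left to right, and each has a label $\lambda(u)$. A site that is absent from a string is regarded as having strength $0$ there.

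An \emph{apex} of a frame is a position $c\in[p+10W,q-10W]$ with
\[ h(i)\le h(c)-\min(|i-c|,m)\qquad\text{for all }i\in[p,q]. \]
A site is an \emph{anchor} if it has a frame of score at least $2T$ with an apex. By Lemma~\ref{lem:overlap}, all such frames of a site have the same apex. We also place a \emph{sentinel} before all sites. It is an anchor with a special label $\bot$, infinite strength and apex $0$. All of these objects can be computed in time $n(\log n)^{O(1)}$.

To compare a string with a subsequence, we keep the original positions and treat a deleted symbol as a step of length $0$ and height $0$. Suppose one symbol is deleted. If it lies outside the span of a frame, the frame is unchanged. Otherwise each term of the score changes by at most $2$. So a frame of score at least $2$ in one of the two strings is valid in the other, with the same label.

By Lemma~\ref{lem:overlap}, two such frames are equivalent in one string exactly when they are equivalent in the other. This identifies the sites of the two strings, preserving order and labels. Each strength changes by at most one.

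\begin{lemma}\label{lem:one}
When one symbol is deleted, all sites but at most one keep their strength, their status as an anchor or non-anchor, and their apex. The deleted symbol lies after the apex of every anchor before the exceptional site, and before the apex of every anchor after it.
\end{lemma}
\begin{proof}
Let the $d$-th symbol be deleted. Consider a frame with score at least $2$ in one of the two strings, which we call its home. Call it \emph{pinned} if every frame with the same core, and at least the same score at home, has $d$ in its span. A site without a pinned frame keeps all three properties, because a frame whose span avoids $d$ is the same in both strings.

Suppose two different sites have pinned frames $(a,p,q,b)$ and $(a',p',q',b')$, with $q<p'$. Then $a'<d\le b$. Let $g$ and $g'$ be the height functions of their homes, and put
\[ \Delta=g(b)-g(a'),\qquad \Delta'=g'(b)-g'(a'). \]
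We have $|\Delta-\Delta'|\le1$. If $a'<q$, then $a'$ lies in the first core within $W+1$ of $q$, so $\Delta\ge3H/4$. Likewise, if $b>p'$ then $\Delta'\le-3H/4$.

If $\Delta\le0$, it follows that $a'\ge q$. Replacing $b$ by $a'$ in the first frame does not lower its score and removes $d$ from its span. If $\Delta\ge1$, then $\Delta'\ge0$, so $b\le p'$. Replacing $a'$ by $b$ does the same for the second frame. Both cases contradict pinning.

Finally, $d$ lies within $W+1$ of the core of a pinned frame. The apex of any other site lies at least $10W$ inside a disjoint core, or is the apex $0$ of the sentinel.
\end{proof}

\subsection{A vector with one change per deletion}

For $1\le j\le J$, put $\theta_j=4Kj$ and $\tau_j=4K(J+j)$.

\begin{df}
A site $u$ is a \emph{$j$-host} if $s(u)>\tau_j+K$. It is \emph{$j$-critical} if $|s(u)-\theta_j|\le K$ or $\tau_j-K-1\le s(u)\le\tau_j+K$. A site $v$ \emph{raises flag $j$} if
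\begin{itemize}
\item[(a)] $\tau_j-K\le s(v)\le\tau_j+K+1$, or
\item[(b)] $v$ is a $j$-host, and some $j$-critical site lies after $v$ with no $j$-host in between.
\end{itemize}
\end{df}

The apexes divide the string into \emph{gaps}. Each site belongs to the gap of the last anchor at or before it. The \emph{mass} of an anchor is the length of its gap plus the number of flags raised by the sites of that gap. An anchor \emph{raises flag $0$} if its mass is odd.

\begin{df}
For a label $\lambda$ and $0\le j\le J$, let $\Phi_y(\lambda,j)$ be the number of sites of $y$ that have label $\lambda$ and raise flag $j$.
\end{df}

\begin{lemma}\label{lem:phi}
If $y'$ is obtained from $y$ by one deletion, then $\|\Phi_y-\Phi_{y'}\|_1=1$.
\end{lemma}
\begin{proof}
First consider the effect on the flags $j\ge1$ when the strength of a single site $u$ moves between $s$ and $s+1$. Flag $j$ can change only in the following cases.
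\begin{itemize}
\item If $s\in\{\theta_j-K-1,\ \theta_j+K,\ \tau_j-K-2\}$, then $u$ starts or stops being $j$-critical. Only the flag of the preceding $j$-host can change.
\item If $s=\tau_j+K$, then $u$ switches between $j$-critical and $j$-host. It raises flag $j$ in both states by (a). Again only the flag of the preceding $j$-host can change.
\item If $s\in\{\tau_j-K-1,\ \tau_j+K+1\}$, only the flag of $u$ can change.
\end{itemize}
These values of $s$ are distinct over all $j$, and all are below $T-1$. So at most one flag changes.

Now apply Lemma~\ref{lem:one}. If no site is exceptional, one mass drops by one and nothing else changes.

Suppose the exceptional site $u$ is an anchor in neither string. Every anchor is a $j$-host for all $j$. Hence $u$, the preceding $j$-host and the deleted symbol all belong to the same gap. If a flag $j\ge1$ changes, the parity of that gap's mass stays the same. If none changes, the parity flips. Either way exactly one flag changes.

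Suppose $u$ is an anchor in at least one string. Its strength is then at least $T-1$ in both, so no flag $j\ge1$ changes. Give $u$ mass $0$ where it is not an anchor. The masses of $u$ and of the preceding anchor have a sum that drops by exactly one, and all other masses are unchanged. So exactly one flag $0$ changes.
\end{proof}

\subsection{Regular strings}

Fix $x\in\{0,1\}^n$, and let $y$ be $x$ or a subsequence of it. A site $u$ of $y$ is \emph{trusted} if it is the sentinel, or if for some $j\ge1$
\begin{equation}\label{eq:trust}
s_y(u)\ge\theta_j\quad\text{and}\quad\Phi_x(\lambda(v),j)=0,
\end{equation}
where $v$ is the nearest site before $u$ with $s_y(v)\ge\tau_j$. The \emph{trusted list} of $y$ is the sequence of labels of its trusted sites. It is computable from $y$ and $\Phi_x$.

We will require two conditions on $x$:
\begin{itemize}
\item[(R1)] there are no $5t$ consecutive sites of strength below $T$;
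\item[(R2)] no label is used by more than $M$ sites.
\end{itemize}

\begin{lemma}\label{lem:strong}
Under (R1) and (R2), every site of $x$ of strength at least $\theta_J$ is trusted. In particular, so is every site that raises a flag.
\end{lemma}
\begin{proof}
By (R1), the site $v$ in \eqref{eq:trust} is one of the $5t$ sites preceding $u$, whatever $j$ is. At most $5tM$ sites share a label with one of these. Each of them raises at most $5t$ flags $j\ge1$: at most one by (a), and fewer than $5t$ by (b), since a site is critical for at most one $j$. So \eqref{eq:trust} fails for at most $25Mt^2<J$ values of $j$.
\end{proof}

A \emph{cut} of $x$ is the sentinel, or a trusted site $u$ such that $\Phi_x(\lambda(u),0)\ne0$ and no other trusted site has label $\lambda(u)$. By Lemma~\ref{lem:strong}, every cut is an anchor. The apexes of the cuts divide $x$ into \emph{cells}, and each site belongs to the cell of the last cut at or before it. Join two cells if they contain trusted sites with the same label, and call the connected components \emph{groups}. The \emph{labels of a group} are those of its trusted sites. Different groups have disjoint sets of labels.

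In each gap, the length plus the number of flags, now including flag $0$, is even. Cells are unions of gaps, and all flags are raised by trusted sites. Hence every group $G$ satisfies
\begin{equation}\label{eq:parity}
\text{total length of the cells of }G\ \equiv\sum_{\lambda\text{ a label of }G}\ \sum_{j=0}^J\Phi_x(\lambda,j)\pmod 2 .
\end{equation}

\begin{df}
A string $x\in\{0,1\}^n$ is \emph{regular} if it satisfies (R1), (R2) and:
\begin{itemize}
\item[(R3)] no run of $M$ consecutive labels occurs twice in its trusted list;
\item[(R4)] every cell has length at most $D$, and every group has at most $M$ cells;
\item[(R5)] for $e<p'-p\le k$, the substrings $x(p,p+f+e]$ and $x(p',p'+f+e]$ have no common subsequence of length $f$.
\end{itemize}
\end{df}

Regularity can be tested in time $nk(\log n)^{O(1)}$.

\subsection{Hashing of regular strings}

\begin{theorem}\label{thm:hash}
There is a function $\hash$ on regular strings, of length at most $(2k-1+\frac34\eps k)\log n$, such that $x$ can be recovered from $\hash(x)$ and any subsequence $z$ of $x$ of length $n-k$. Hashing and recovery are deterministic and take time $n(k\log n)^{O(1)}$.
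\end{theorem}

We build the hash in three parts. Throughout, $x$ is regular and $z$ is such a subsequence. Follow the sites through the $k$ deletions, one at a time. This identifies the sites of $x$ and $z$ in a common order, and Lemma~\ref{lem:one} gives
\[ \sum_u|s_x(u)-s_z(u)|\le k . \]
Call $u$ \emph{shaken} if $|s_x(u)-s_z(u)|\ge K$. At most $\lfloor k/K\rfloor$ sites are shaken.

\begin{lemma}\label{lem:list}
A hash of length $(1+\eta+o(1))k\log n$ determines, together with $z$, both $\Phi_x$ and the trusted list of $x$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:phi}, $\|\Phi_x-\Phi_z\|_1\le k$. There are $(2^\ell+1)(J+1)$ coordinates, so Lemma~\ref{lem:mtz} recovers $\Phi_x$ within the stated length. The receiver can now compute the trusted list of $z$.

Let $u$ be a site other than the sentinel, and let $w$ be the nearest site before it with $s_x(w)\ge T$. Suppose no site from $w$ to $u$ inclusive is shaken. We claim that \eqref{eq:trust} has the same outcome in $x$ and $z$ for each $j$.

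Let $v^*$ be the nearest $j$-host of $x$ before $u$. It is not before $w$, so it has strength at least $\tau_j$ in both strings. Each string therefore selects as $v$ either $v^*$ or a later site with $\tau_j-K<s_x(v)\le\tau_j+K$. Such a later site raises flag $j$ in $x$ by (a), and it makes $v^*$ raise flag $j$ by (b). So if either string selects a later site, \eqref{eq:trust} fails in both.

Now suppose both select $v^*$. If $|s_x(u)-\theta_j|\le K$, then $v^*$ raises flag $j$ in $x$, and \eqref{eq:trust} again fails in both. Otherwise $s(u)\ge\theta_j$ holds in both strings or in neither. This proves the claim.

By (R1), a shaken site exempts from the claim only itself and at most $5t$ further sites of $x$. A trusted site of $z$ that is absent from $x$ is shaken. So the two trusted lists are within $O(t\lfloor k/K\rfloor)$ edits of each other.

Pad each list in front so that it starts with $\bot^M$, and form the multiset of its runs of $M+1$ consecutive labels. The two multisets are at distance $O(Mt\lfloor k/K\rfloor)$. Lemma~\ref{lem:mtz} recovers the one for $x$ with $O(M^2t\,(k/K)\log n)=o(k\log n)$ more bits. By (R3), this multiset determines the list, one label at a time.
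\end{proof}

The receiver now knows the labels of the cuts in order, the groups, and the parities \eqref{eq:parity}.

\begin{lemma}\label{lem:cells}
A further hash of length $(k-1+12k/m)(\ell+1)+o(\log n)$ lets the receiver compute the length of every cell, and an estimate of each cell that is correct for all but $7k/m$ of them.
\end{lemma}
\begin{proof}
The \emph{symbol} of a group lists, for each of its cells in order, the length and the hash $\DE_m$ of that cell. By (R4), it has $P=O(Mm\log^2D)=o(\log n)$ bits. Regard it as an element of a fixed $P$-dimensional subspace of $\F_{2^{\ell+1}}$. Give the group a nonzero field element $\alpha$ that encodes its least label. The hash consists of $k+\lfloor12k/m\rfloor$ checks from Lemma~\ref{lem:rs}. The first check is the sum of the symbols and needs only $P$ bits, which gives the stated length.

\emph{Locating the cuts.} For each cut $u$ other than the sentinel, the receiver takes a site of $z$ with label $\lambda(u)$ and strength at least $T-K$. It takes a valid frame of that site, with core $[p,q]$, and selects a highest position in $[p+3W,q-3W]$. If there is no such site, it selects an arbitrary position.

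For the analysis, fix a frame $F$ of $u$ in $x$ with score at least $2T$ and apex $c$. Call $u$ \emph{broken} if the span of $F$ contains at least $m$ deletions, or if some shaken site has label $\lambda(u)$. A symbol lies in at most two of these spans, and cuts have distinct labels. So at most $2k/m+k/K\le3k/m$ cuts are broken.

Let $u$ be unbroken. Then $F$ remains a frame of $u$ in $z$, with score at least $2T-2m$. Any other site of $z$ that the receiver could take is unshaken, so it has strength above $T-2K$ in $x$. It is then trusted in $x$ by Lemma~\ref{lem:strong}, which is impossible because $u$ is a cut. So the receiver takes $u$.

By Lemma~\ref{lem:overlap}, the interval it searches lies in the core of $F$ and contains $c$. In $x$, the apex is the middle of a substring $1^m0^m$, and the rest of the core is lower by at least $m$. After fewer than $m$ deletions, $c$ is still the unique highest position. So the cut is located exactly.

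\emph{Correcting the symbols.} The receiver cuts $z$ at the selected positions and computes a symbol for each group, using $0$ if its pieces are malformed or too long. It erases the groups whose total length violates \eqref{eq:parity}. Count $1$ for an erasure and $2$ for an error.

Consider a group none of whose cells ends or begins at a broken cut. It contributes $0$ if it suffered no deletion, $1$ if it suffered an odd number, and at most $2$ otherwise. These groups contribute at most $k$ in total. At most $6k/m$ other groups exist, and each contributes at most $2$. Lemma~\ref{lem:rs} therefore recovers all the symbols, and with them all the cell lengths.

Finally, $\DE_m$ recovers each cell that suffered at most $m$ deletions and touches no broken cut. At most $k/m+6k/m$ cells are left.
\end{proof}

Divide $x$ into fixed \emph{blocks} with lengths in $[D,2D)$. Concatenate the estimates of the cells, each forced to its correct length. A cell meets at most two blocks, so the result is wrong on at most $14k/m$ blocks.

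\begin{lemma}\label{lem:clean}
A further hash of length $O(k\log n/m)+o(k\log n)$ determines $x$, given $z$ and an estimate that is wrong on at most $14k/m$ blocks.
\end{lemma}
\begin{proof}
Divide the first $D$ symbols of each block into \emph{probes} of length $4f$. For $g=1,2,4,\dots,D/(4f)$, the \emph{$g$-summary} of a block consists of its first $g$ probes and its hash $\DE_{7ge}$. It has $O(g\log n)$ bits, because $e\log^2D=o(\log n)$. We claim that $z$ and all the $g$-summaries give an estimate that is wrong on at most $5k/(ge)$ blocks.

Let $\delta(p)$ be the number of deletions among the first $p$ symbols of $x$. Divide $z$ into \emph{tiles} $z(j,j+f]$ with $j$ a multiple of $f$, using the coordinates of $z$, and discard the last complete tile. Say that this tile \emph{fits at $p$} if $0\le p-j\le k$ and the tile is a subsequence of $x(p,p+f+e]$. By (R5), any two positions at which a tile fits are within $e$ of each other.

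A tile is \emph{heavy} if more than $e$ deletions occurred between its first and last symbols. A tile that is not heavy fits at its true starting position $p_0$, where $p_0-j=\delta(p_0)$. So if it fits at $p$, then $|(p-j)-\delta(p)|\le2e$.

For each known probe, the receiver looks for a tile and a position $p$ at which it fits, with $(p,p+f+e]$ inside the probe. It records the shift $p-j$, or $0$ if it finds none. Call the probe \emph{bad} if it suffered more than $e$ deletions or if a heavy tile fits inside it. There are at most $k/e$ heavy tiles, and each fits inside at most one probe. So at most $2k/e$ probes are bad.

The surviving symbols of any other probe contain two consecutive complete tiles, and the first of these fits inside the probe. The recorded shift is therefore within $2e$ of a value of $\delta$ in the probe.

For a block $x(a,b]$, let $\hat\delta$ be a median of its $g$ recorded shifts. Suppose fewer than $g/2$ of these probes are bad and the block suffered $r\le ge$ deletions. Then $\hat\delta\in[\delta(a)-2e,\delta(b)+2e]$. Hence $z(a-\hat\delta,b-\hat\delta]$, truncated at the ends of $z$, is within $r+2(r+2e)\le7ge$ edits of the block, and $\DE_{7ge}$ recovers the block. The supposition fails for at most $4k/(ge)+k/(ge)$ blocks, which proves the claim.

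The hash contains checks from Lemma~\ref{lem:rs} that correct
\begin{itemize}
\item $\lfloor14k/m\rfloor$ errors among the $1$-summaries;
\item $\lfloor5k/(ge)\rfloor$ errors among the $2g$-summaries, for each $g<D/(4f)$;
\item $\lfloor5k/(ge)\rfloor$ errors among the blocks themselves, for $g=D/(4f)$.
\end{itemize}
At each level the receiver computes the summaries of its current estimate, corrects them, and applies the claim to get the next estimate. The last set of checks yields $x$. The first level costs $O(k\log n/m)$ bits. Each of the $O(\log D)$ other levels costs $O(k\log n/e)$ bits, and $\log D=o(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
Concatenate the hashes of Lemmas~\ref{lem:list}, \ref{lem:cells} and \ref{lem:clean}. The total length is at most
\[ (2k-1)\log n+\big(2\eta+O(1/m)+o(1)\big)k\log n, \]
where the constant in $O(1/m)$ is absolute. For large $A$ this is at most $(2k-1+\frac34\eps k)\log n$. The hash $\DE$ is applied only to strings of polylogarithmic length, and each probe is compared with $O(k+1)$ tiles. So every step takes time $n(k\log n)^{O(1)}$.
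\end{proof}

\section{Encoding into regular strings}\label{sec:enc}

We first cover the irregular strings by simple events. An event on $\{0,1\}^n$ has \emph{width} $S$ if it is decided by a program that reads the string once, from left to right, and has at most $S$ states at each step.

\begin{lemma}\label{lem:events}
One can construct, in time $n^{O(M)}$, a family $\mathcal B$ of $n^{O(M)}$ events of width $n^{O(M)}$ such that every string outside their union is regular, and their probabilities under the uniform distribution sum to $o(1)$.
\end{lemma}
\begin{proof}
\emph{Perfect strings.} Call a string of length $\Lambda$ a \emph{perfect core} if:
\begin{itemize}
\item[(i)] on each of its consecutive pieces of length $W$, the last possibly shorter, the height stays within $H/25$ of its value at the start of the piece;
\item[(ii)] $|S_i(0)|\ge2H$ for all $i$;
\item[(iii)] it has an apex, with $[p,q]=[0,\Lambda]$.
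\end{itemize}
A uniform string of length $\Lambda-2m$ has the following three properties with probability $1-o(1)$.

First, (i) holds with $H/100$ in place of $H/25$. There are $O(\log^5n)$ pieces, and by the maximal form of Hoeffding's inequality each fails with probability at most $2\exp(-\Omega(A^2\log\log n))$. Second, $|S_i(0)|\ge3H$ for all $i$, since this fails with probability $O(\ell H/\sqrt Q)=O(\ell^{-1/2})$. Third, the first maximum of the height is at least $10W$ from both ends, by the arcsine law and $W=o(\Lambda)$.

Insert $1^m0^m$ at that maximum. This map is injective, changes heights by $O(m)$, and produces a perfect core. So perfect cores have probability at least $4^{-m}/2$.

A \emph{perfect frame} is a perfect core preceded by $W/2$ symbols that descend by at least $2H$, and followed by $W/2$ symbols that ascend by at least $2H$. It has $\omega\le4H/25$, so its score is at least $2T$. The descent and the ascent each have probability $\exp(-O(H^2/W))=(\log n)^{-O(A^2)}$, by the standard lower bound on binomial tails.

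A \emph{perfect pair} is a concatenation of two perfect frames whose apexes are at odd distance. Two independent perfect frames have apex offsets of equal parity with probability at least $1/2$, and their length $\Lambda+W$ is odd. So for $C$ large, a uniform string of length $2(\Lambda+W)$ is a perfect pair with probability at least $(2\log n)/t$.

In any string containing a perfect pair, both frames give anchors, and there is no room for a site between them. The first anchor thus raises no flag $j\ge1$, and its mass is odd. So it raises flag $0$.

\emph{The events.} Divide $x$ into consecutive \emph{windows} of length $L$, ignoring the remainder. Each window consists of $t$ substrings of length $2(\Lambda+W)$. The family $\mathcal B$ has three kinds of events.
\begin{itemize}
\item[(B1)] For each window: none of its $t$ substrings is a perfect pair.
\item[(B2)] For each set $P$ of at most $2M$ positions, with disjoint intervals $[p,p+\ell Q]\subseteq[0,n]$, that can be covered by $M+1$ intervals of length $2D$: the set $\{\sg(p):p\in P\}$ has at most $|P|-M$ elements.
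\item[(B3)] For each pair $p,p'$ in (R5): the two substrings have a common subsequence of length $f$.
\end{itemize}
An event (B1) is decided with $O(\log n)$ bits of memory, by keeping running sums, running maxima and the last $2m$ symbols. An event (B2) needs at most $2M$ stored labels, and an event (B3) needs two stored substrings. So the widths are as claimed.

Each event (B1) has probability at most $n^{-2}$.

There are $n^{M+1+o(1)}$ events (B2). The vectors $\sg(p)$ for $p\in P$ are independent and uniform, so each event has probability $O_M(2^{-\ell M})$. Their total is at most $n^{1-\eta M+o(1)}=o(1)$.

For (B3), there are $\binom{f+e}{e}^2=n^{o(1)}$ ways to choose the two subsequences. Since $p'-p>e$, each of the $f$ equations ties a new bit to an earlier one. The total is at most $n^{2+o(1)}2^{-f}=o(1)$.

\emph{Regularity.} Suppose $x$ avoids all the events. Then (R5) is immediate. Every window contains an anchor, and different sites have disjoint cores of length at least $\Lambda-W$. Since $2L/(\Lambda-W)<4.5t$, this gives (R1).

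Represent each site by the start of one of its cores. The \emph{excess} of a set of sites is its size minus its number of distinct labels. A set of excess at least $M$ has a subset of at most $2M$ sites with excess $M$. So by (B2), no set covered by $M+1$ intervals of length $2D$ has excess $M$ or more. This gives (R2) at once.

By Lemma~\ref{lem:strong}, every window contains a trusted site. So $M$ consecutive trusted sites lie in an interval of length $2D$. A repeated run of $M$ labels would give excess at least $M$ in two such intervals, which proves (R3).

Any $2M$ consecutive windows contain $2M$ anchors that raise flag $0$. Suppose each shares its label with some other site. Adding at most $M$ such other sites then gives a set of excess at least $M$, covered by $M+1$ intervals, which is impossible. So one of these anchors has a unique label and is a cut. Hence cells have length at most $(2M+2)L\le D$.

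Finally, the sites of a cell lie in an interval of length $2D$. A group with more than $M$ cells would contain $M+1$ cells joined by a tree of $M$ equalities of labels. The sites involved would have excess at least $M$. This proves (R4).
\end{proof}

\begin{lemma}\label{lem:encode}
\begin{itemize}
\item[(a)] There is an injection from $\{0,1\}^{n-1}$ into the regular strings of length $n$ that can be computed and inverted deterministically in time $n^{O(M)}$.
\item[(b)] There is a map $G$ from seeds of $O(M\log^2n)$ bits to $\{0,1\}^n$, computable in time $n(\log n)^{O(1)}$, such that for every $s\in\{0,1\}^n$ the string $s\oplus G(\xi)$ is regular for at least half of the seeds $\xi$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Following~\cite{GSY}, for a prefix $w$ put
\[ \nu(w)=2^{n-|w|}-\sum_{B\in\mathcal B}\big|\{x\in B:x\text{ begins with }w\}\big| . \]
Dynamic programming computes $\nu(w)$ in time $n^{O(M)}$. We have $\nu(w)=\nu(w0)+\nu(w1)$, and $\nu$ is at least $2^{n-1}$ on the empty prefix.

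Read the message as an integer $i$, and maintain $0\le i<\nu(w)$, starting from the empty prefix. If $i<\nu(w0)$, append $0$ to $w$. Otherwise subtract $\max(\nu(w0),0)$ from $i$ and append $1$. Both moves preserve the invariant. The final string $x$ has $0\le i<\nu(x)\le1$, so $i=0$ and $x$ lies in no event. The message is the sum of the amounts subtracted, and these can be recomputed from $x$.

(b) Nisan's generator~\cite{Nis} has seed length $O(\log n\cdot\log(nS/\gamma))$, and it preserves the probability of every event of width $S$ up to an additive error $\gamma$. Translating an event by $s$ does not change its width or its probability. Take $\gamma=1/(4|\mathcal B|)$ and apply a union bound.
\end{proof}

\section{The encoding/decoding scheme: proof of Theorems~\ref{thm:main} and~\ref{thm:fast}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Lemma~\ref{lem:encode}(a), with $n+1$ in place of $n$, to map the message $s$ to a regular string $x$. Let $E$ be the code of Lemma~\ref{lem:de} for $k$ edits, and set
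\[ \enc(s)=\langle\, x,\ E(\hash(x))\,\rangle . \]
The hash has $\Theta(k\log n)$ bits, so $E$ adds $O(k(\log\log n)^2)$ bits. By Theorem~\ref{thm:hash}, the redundancy is at most $(2k-1+\eps k)\log n$ for large $n$.

After $k$ deletions, the first $|x|-k$ received symbols form a subsequence of $x$. Likewise, the last $|E(\hash(x))|-k$ symbols form a subsequence of $E(\hash(x))$. The decoder recovers $\hash(x)$ from the latter, recovers $x$ by Theorem~\ref{thm:hash}, and inverts the injection. The running time is $n^{O(M)}=n^{O(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Draw seeds $\xi$ until $x=s\oplus G(\xi)$ passes the test for regularity. By Lemma~\ref{lem:encode}(b), at most two draws are needed in expectation. Output $\langle x,E(\hash(x),\xi)\rangle$. The decoder recovers $\xi$ and $x$ as above and returns $x\oplus G(\xi)$. Every output begins with a regular string, so decoding never fails. The seed adds $O_\eps(\log^2n)$ bits, and all steps take time $n(k\log n)^{O(1)}$.
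\end{proof}

\section{Concluding remarks}\label{sec:end}

The main open question is whether redundancy $(1+o(1))k\log n$ is achievable. Our hash spends about $k\log n$ bits on $\Phi_x$ and about as many on the symbols of the groups. The first part cannot see two edits that cancel inside a cell, which is why we need the second.

For $k=n^\gamma$, the greedy bound is about $2k\log(n/k)$, and our redundancy exceeds it by a factor of about $1/(1-\gamma)$. Removing this factor efficiently is also open.

By Levenshtein's equivalence~\cite{Lev66}, our codes also correct any $k$ insertions and deletions. Our efficient decoder handles only deletions, because an insertion next to an apex can make its location ambiguous. It would be useful to extend the decoder to insertions, and to make the encoder of Theorem~\ref{thm:fast} deterministic.

\begin{thebibliography}{99}
\bibitem{BGZ} J.~Brakensiek, V.~Guruswami, and S.~Zbarsky. Efficient low-redundancy codes for correcting multiple deletions. \emph{IEEE Trans. Inform. Theory}, 2018. arXiv:1507.06175.
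\bibitem{BWHV} Q.~D. Bui, S.~Wang, M.~Hagiwara, and V.~K. Vu. Seed recycling: explicit codes for mixed synchronization errors matching the leading term of the Gilbert--Varshamov bound. arXiv:2610.15631.
\bibitem{CJLW} K.~Cheng, Z.~Jin, X.~Li, and K.~Wu. Deterministic document exchange protocols, and almost optimal binary codes for edit errors. \emph{FOCS}, 2018. arXiv:1804.05776.
\bibitem{EGa} E.~En Gad. Polynomially larger deletion codes by linear hashing of substring counts. arXiv:2609.19493.
\bibitem{EGb} E.~En Gad. Explicit codes correcting $t$ edits with redundancy coefficient $2t-1$. arXiv:2612.29627.
\bibitem{GSY} R.~Gabrys, S.~Singhvi, and E.~Yaakobi. Making every edit count: efficient binary edit correction at the Gilbert--Varshamov bound. arXiv:2611.04023.
\bibitem{GH} V.~Guruswami and J.~H{\aa}stad. Explicit two-deletion codes with redundancy matching the existential bound. \emph{IEEE Trans. Inform. Theory}, 2021.
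\bibitem{Hae} B.~Haeupler. Optimal document exchange and new codes for insertions and deletions. \emph{FOCS}, 2019. arXiv:1804.03604.
\bibitem{IMS} U.~Irmak, S.~Mihaylov, and T.~Suel. Improved single-round protocols for remote file synchronization. \emph{INFOCOM}, 2005.
\bibitem{Lev66} V.~I. Levenshtein. Binary codes capable of correcting deletions, insertions, and reversals. \emph{Soviet Physics Doklady}, 1966.
\bibitem{LSYG} Y.~Li, Y.~Sun, Z.~Ye, and G.~Ge. Two-edit correcting codes approaching the GV bound with linear-time encoding and decoding. arXiv:2612.34138.
\bibitem{MTZ} Y.~Minsky, A.~Trachtenberg, and R.~Zippel. Set reconciliation with nearly optimal communication complexity. \emph{IEEE Trans. Inform. Theory}, 2003.
\bibitem{Nis} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 1992.
\bibitem{SB} J.~Sima and J.~Bruck. On optimal $k$-deletion correcting codes. \emph{IEEE Trans. Inform. Theory}, 2021.
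\bibitem{SGB} J.~Sima, R.~Gabrys, and J.~Bruck. Optimal systematic $t$-deletion correcting codes. \emph{ISIT}, 2020.
\bibitem{XC} H.~Xie and Z.~Chen. Explicit edit codes via multicoloring. arXiv:2611.16835.
\end{thebibliography}

\end{document}
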